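\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Prescribing the topological changes along the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which topological changes a mean curvature flow of closed hypersurfaces in $\R^{n+1}$ can undergo through nondegenerate singularities. Every finite sequence of ambient surgeries of the permitted indices is performed by some flow, with exactly one singular point for each surgery. In the mean convex case, every Morse function on a compact domain with no critical points of index $0$ or $1$ is realised up to isotopy. In particular, a mean convex sphere can evolve into the boundary of a tubular neighbourhood of any closed submanifold of codimension at least three. The main step is to attach a thin handle to an arbitrary hypersurface so that it pinches at a single point and then retracts smoothly.
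\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A closed hypersurface moving by mean curvature keeps its isotopy class for as long as it is smooth, so every change in its topology is due to a singularity. In high dimensions such a change can make the topology more complicated. White \cite{Whi95} showed this for certain symmetric spheres, without identifying the later time slices. Diederen \cite{Die26} recently gave a precise example: a mean convex $\Sb^{p+q-1}\subset\R^{p+q}$ which forms one isolated $\R^p\times\Sb^{q-1}$ singularity and immediately becomes a smooth $\Sb^{p-1}\times\Sb^q$. The construction relies on $SO(p)\times SO(q)$ symmetry, and follows the flow for a short time past its first singularity.

The restrictions on topological change are now well understood for generic singularities. Sun, Wang and Xue \cite{SWX25} proved that a nondegenerate cylindrical singularity is isolated and performs a surgery. Building on \cite{SX22,Sze26}, Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS26} proved that generic flows in $\R^3$, and generic mean convex flows in all dimensions, have only spherical and nondegenerate cylindrical singularities. Bamler, Schulze and Wang \cite{BSW26} associate a Morse function to any flow with cylindrical singularities. In this paper we prove the converse: every sequence of surgeries allowed by this theory does occur.

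Throughout, $n\geq2$, closed hypersurfaces in $\R^{n+1}$ are smooth and embedded but may be disconnected or empty, and isotopies are ambient. A singular point has \emph{type $0$} if its tangent flow is a round sphere. It has \emph{type $k$}, where $1\leq k\leq n-1$, if it is a nondegenerate $\R^k\times\Sb^{n-k}$ singularity (see Section \ref{sec:nondeg}). A \emph{Morse flow} is a flow of closed hypersurfaces all of whose singular points are of these types.

Let $M$ be a closed hypersurface, and let $D$ be an embedded $k$-disc which meets $M$ transversally and exactly along $\pa D$. Write $M=\pa K$, where $K$ is the closed region, bounded or not, with $K\cap D=\pa D$. To \emph{attach a $k$-handle} to $M$ along $D$ is to take the boundary of the smoothed union of $K$ and a thin neighbourhood of $D$. For $k=0$ this adds a small round sphere. Our main result is the following.

\begin{thm}\label{thm:main}
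Let $\Sigma_0,\dots,\Sigma_N$ be closed hypersurfaces in $\R^{n+1}$ with $\Sigma_N=\emptyset$, and let $k_1,\dots,k_N\in\{0,\dots,n-1\}$. The following are equivalent:
\begin{enumerate}[(1)]
\item for each $i\geq 1$, $\Sigma_{i-1}$ is isotopic to a hypersurface obtained by attaching a $k_i$-handle to $\Sigma_i$;
\item there is a mean curvature flow $\{M_t\}_{t\geq0}$ with exactly $N$ singular points, of types $k_1,\dots,k_N$ and at times $t_1<\dots<t_N$, such that $M_t$ is isotopic to $\Sigma_i$ for $t_i<t<t_{i+1}$, where $t_0=0$ and $t_{N+1}=\infty$.
\end{enumerate}
Moreover, the initial data of the flows in (2) form an open set in the smooth topology.
\end{thm}

The implication (2)$\Rightarrow$(1) is due to \cite{SWX25}, and the new statement is (1)$\Rightarrow$(2). The handles may be knotted or linked, and may lie on either side of the hypersurface. If they all lie on the outside, the flow can be made mean convex, and one isotopy then works for all the time slices at once. Recall that a hypersurface is \emph{strictly $\ell$-convex} if the sum of its $\ell$ smallest principal curvatures is positive. The case $\ell=n$ is mean convexity.

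\begin{thm}\label{thm:convex}
Let $\Omega\subset\R^{n+1}$ be a compact smooth domain and let $1\leq\ell\leq n$. Let $f:\Omega\to[0,\infty)$ be a Morse function with $f^{-1}(0)=\pa\Omega$ whose critical points $p_1,\dots,p_N$ are interior, and suppose that
\[0=a_0<f(p_1)<a_1<\dots<a_{N-1}<f(p_N).\]
Suppose that $p_i$ has index $n+1-k_i$ with $k_i\leq\ell-1$. Then there is a diffeomorphism $\Phi$ of $\R^{n+1}$, isotopic to the identity, such that $K_0=\Phi(\Omega)$ is strictly $\ell$-convex and its mean curvature flow $\{K_t\}$ has the following properties:
\begin{enumerate}[(1)]
\item it has exactly $N$ singular points, of types $k_1,\dots,k_N$ and at times $t_1<\dots<t_N$;
\item there are times $0=s_0<t_1<s_1<\dots<s_{N-1}<t_N$ with $K_{s_i}=\Phi(\{f\geq a_i\})$.
\end{enumerate}
\end{thm}

The bound $k_i\leq\ell-1$ is necessary, since a strictly $\ell$-convex flow has no $\R^k\times\Sb^{n-k}$ singularity with $k\geq\ell$ \cite{HK17}. In view of \cite{DHS26}, the two theorems describe the sequences of surgeries performed by generic flows in $\R^3$ and by generic mean convex flows in every dimension. For flows which start from a sphere we obtain the following.

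\begin{cor}\label{cor:sphere}
Consider mean convex Morse flows in $\R^{n+1}$ which start from an unknotted sphere.
\begin{enumerate}[(1)]
\item Let $Y\subset\R^{n+1}$ be a closed submanifold of dimension $d$. Some such flow has a smooth time slice isotopic to the boundary of a tubular neighbourhood of $Y$ if and only if $d\leq n-2$. In that case the initial sphere can be taken strictly $(d+2)$-convex.
\item If $n+1=p+q$ with $p,q\geq2$, some such flow has exactly three singular points, of types $p$, $p-1$ and $0$ in this order, and is an embedded $\Sb^{p-1}\times\Sb^q$ between the first two.
\item If $n\geq4$, every finitely presented group is the fundamental group of a smooth time slice of some such flow.
\end{enumerate}
\end{cor}

Statement (2) contains the main theorem of \cite{Die26}. It adds that the singularity is nondegenerate, that the example is stable, and that the flow is known up to extinction.

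Flows forming one nondegenerate singularity of a given type were constructed in \cite{SX26,Sze26}; see also \cite{CDS26}. Chen \cite{Che26} constructed rotationally symmetric surfaces with degenerate neckpinches at their first $N$ singular times. The static counterpart of Theorem \ref{thm:convex}, that attaching handles of these indices can preserve $\ell$-convexity, is due to Lawson and Michelsohn \cite{LM84} and Sha \cite{Sha87}. What we need beyond these results is control of the entire evolution of a handle, in the absence of symmetry.

\subsection{Overview}
We build the flow backwards, one singularity at a time. Given a flow, we attach a very thin handle to its initial datum. We show that the handle pinches at one point and retracts with no further singularities, leaving a hypersurface close to a time slice of the given flow. The later singularities survive because nondegenerate singularities are stable.

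Section \ref{sec:prelim} collects the results we quote and some evolution equations. In Section \ref{sec:model} we study the flow of a hyperboloid, which models the centre of the handle. As in \cite{AAG95,Die26}, we use the signs of the components of the normal to locate the singularity. In Section \ref{sec:handle} we construct the handle, by an explicit variant of the constructions in \cite{LM84,Sha87}. In Section \ref{sec:retraction} we show that it retracts smoothly and complete the proofs.

The key estimate concerns $J=\ip{V}{\nu}$, where $V$ is a vector field pointing towards the centre of the handle. A positive lower bound for $J$ excludes singularities. Since $V$ is not a Killing field, the equation for $J$ contains an error of size $|A|$. We absorb this error by working with $J-c/H$, suitably modified where $H$ is not large.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weak flows}
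By a \emph{flow} we mean a unit-regular, cyclic mod $2$, integral Brakke flow. Every closed hypersurface is the initial datum of a flow, which agrees with the classical solution while the latter exists \cite{Ilm94,Whi05,Whi09}. Smooth initial data are always assumed to be attained smoothly on compact sets. The singular set of a flow is closed. Our time slices bound regions $K_t$, and $\nu$ is the outward normal, so that the velocity is $-H\nu$. We use the following standard facts.

\begin{enumerate}[(F1)]
\item A sequence of flows with locally uniformly bounded area subconverges to a flow. At positive times the supports converge locally in the Hausdorff sense, and the convergence is smooth near regular points of the limit \cite{Ilm94,Whi05,SW20}.
\item Suppose that the initial data of such a sequence converge to $\Sigma$ smoothly, with multiplicity one, in an open set $O$. Then on each compact subset of $O$ the flows are eventually smooth for a uniform time, with uniform bounds for $A$ and its derivatives up to $t=0$. In particular, their slices at times $t_j\to0$ converge smoothly to $\Sigma$ in $O$. This is pseudolocality \cite[Theorem 1.5]{INS19} combined with interior estimates \cite{EH91}.
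\item Suppose that a flow is smooth in $B\times[t',t'')$, where $B$ is an open ball, and that $\ip{\nu}{e}\geq\delta>0$ there for a fixed vector $e$. Then it has no singular point in $B\times\{t''\}$. Indeed, a segment in $B$ parallel to $e$ can leave $K_t$ but cannot enter it. Each slice is therefore a single graph of bounded gradient, and the curvature estimate of \cite{EH91} applies.
\end{enumerate}

\subsection{Nondegenerate singularities}\label{sec:nondeg}
For $1\leq k\leq n-1$ we set $m=n+1-k\geq2$ and write points as $X=(x,y)\in\R^k\times\R^m$. Suppose that a flow of bounded entropy has the multiplicity one cylinder $\R^k\times\Sb^{m-1}(\varrho)$, $\varrho=\sqrt{2(m-1)}$, as its tangent flow at $(0,T)$. Then the rescaled flow $e^{\tau/2}M_{T-e^{-\tau}}$ is the graph of a function $u(\cdot,\tau)$ over larger and larger parts of the cylinder.

\begin{thm}[{\cite[Theorem 1.2]{SX22}}]\label{thm:normal}
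As $\tau\to\infty$, one of the following holds in the $H^1$ norm on each fixed ball. Either $u=O(e^{-b\tau})$ for some $b>0$, or, after a rotation of $\R^k$,
\[u=\frac{\varrho}{4\tau}\sum_{i\in I}(x_i^2-2)+o(\tau^{-1})\qquad\text{for some }\emptyset\neq I\subset\{1,\dots,k\}.\]
\end{thm}

The singularity is \emph{nondegenerate} if the second alternative holds with $I=\{1,\dots,k\}$.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.3]{SWX25}}]\label{thm:SWX}
A singular point of type $k\geq1$ has a spacetime neighbourhood which contains no other singular point and in which the flow is mean convex and noncollapsed. In this neighbourhood the earlier slices are obtained from the later ones, up to isotopy, by attaching a $k$-handle. A Morse flow has finitely many singular points and is the only flow with its initial datum.
\end{thm}

It follows that $H\to\infty$ as we approach such a point. Otherwise, by noncollapsing and monotonicity, the earlier regions $K_t$ would all contain a ball of fixed radius whose closure contains the point. This is impossible, since the tangent flow is a cylinder.

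We also need the stability of nondegenerate singularities, which comes from \cite{SX26,SWX25}. We use the local form recorded in \cite{DHS26}, where flows are compared in the topology of Brakke convergence under an entropy bound.

\begin{thm}[{\cite[Theorem 4]{DHS26}, see also \cite[Theorem 1.3]{SX26}}]\label{thm:stable}
Let $\Mc^j\to\Mc$ be flows with uniformly bounded entropy, and let $P$ be a singular point of $\Mc$ of type $k\geq1$. If $\delta>0$ is small enough, then for all large $j$ the flow $\Mc^j$ has exactly one singular point in the parabolic $\delta$-neighbourhood of $P$, and this point has type $k$.
\end{thm}

\begin{lem}\label{lem:open}
Let $\Mc$ be a Morse flow whose singular points occur at distinct times. Every flow whose initial datum is smoothly close enough to that of $\Mc$ is a Morse flow with singular points of the same types in the same order. At each fixed regular time of $\Mc$, its slice is smoothly close to that of $\Mc$.
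\end{lem}

\begin{proof}
Let the initial data of $\Mc^j$ converge smoothly to that of $\Mc$. By (F1), (F2) and uniqueness, $\Mc^j\to\Mc$, smoothly away from the singular points. Theorem \ref{thm:stable} deals with the points of type $k\geq1$. Shortly before a singularity of type $0$, the relevant component of $\Mc$ is strictly convex. The same is then true of $\Mc^j$, and this component shrinks to a round point by \cite{Hui84}.
\end{proof}

\subsection{Evolution equations}
Let $\Lc=\pa_t-\Delta-|A|^2$. Along a smooth flow, $\Lc H=0$ and $\Lc\nu=0$, while $(\pa_t-\Delta)\phi=-\tr_{M}D^2\phi$ for a function $\phi$ on $\R^{n+1}$. So for a vector field $V$, the function $J=\ip{V}{\nu}$ satisfies
\begin{equation}\label{eq:J}
\Lc J=E:=-2\sum_{i,j}A_{ij}\ip{D_{e_i}V}{e_j}-\ip{\tr_MD^2V}{\nu},
\end{equation}
where $\{e_i\}$ is an orthonormal tangent frame. In particular $\Lc J=0$ if $V$ is a Killing field. For a positive function $Q$ we have
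\begin{equation}\label{eq:inverse}
\Lc\Big(-\frac1Q\Big)=\frac{2|A|^2}{Q}+\frac{\Lc Q}{Q^2}+\frac{2|\nabla Q|^2}{Q^3}.
\end{equation}

The field $V=(-x,0)$ plays a special role. For it, $E=2H-2a$, where $a=\sum A_{ij}\ip{Pe_i}{e_j}$ and $P$ is the projection onto $\R^m$. Since $a^2\leq m|A|^2$, we obtain
\begin{equation}\label{eq:key}
HE=2H^2-2Ha\geq-\frac{a^2}{2}\geq-\frac m2|A|^2.
\end{equation}
Finally, let $s=|x|$ and consider the boundary of $\{|y|\leq r(s)\}$. With $w=\sqrt{1+(r')^2}$, it has $J=sr'/w$ for this field, and its principal curvatures are
\begin{equation}\label{eq:curv}
\frac{1}{rw}\ \ (m-1\text{ times}),\qquad-\frac{r'}{sw}\ \ (k-1\text{ times}),\qquad-\frac{r''}{w^3}.
\end{equation}

\section{Pinching of a hyperboloid}\label{sec:model}

In this section we fix $1\leq k\leq n-1$ and $\eta>0$ with $\eta^2\leq1/(10n)$, and we take $V=(-x,0)$. We study the boundary $\Gamma_0$ of
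\[K_0=\big\{|y|\leq\eta\sqrt{1+|x|^2}\big\}.\]
By \eqref{eq:curv}, $H>0$ on $\Gamma_0$. On the asymptotic cone $\Gamma_\infty=\{|y|=\eta|x|\}$ we have, away from the vertex,
\begin{equation}\label{eq:cone}
J>0\qquad\text{and}\qquad JH=\gamma:=\frac{m-1-(k-1)\eta^2}{1+\eta^2}>\frac m3.
\end{equation}
Our goal is the following result.

\begin{prop}\label{prop:model}
Let $\{\Gamma_t\}$ be a flow of bounded entropy starting from $\Gamma_0$. There are times $0<T<t_*$ such that $(0,T)$ is the only singular point with $t\leq t_*$, and it has type $k$. Moreover, $J>0$ and $JH>m/3$ on $\Gamma_{t_*}$.
\end{prop}

We first apply (F2) to the parabolic rescalings of the flow by $\lambda^{-1}$, with $\lambda\to\infty$. This shows that on any bounded time interval the flow is smooth outside a large ball, and that uniformly in $t$
\begin{equation}\label{eq:far}
\lambda^{-1}\Gamma_t\to\Gamma_\infty\quad\text{smoothly away from the origin.}
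\end{equation}
In particular, for large $|X|$ the mean curvature is comparable to $|X|^{-1}$ and $JH$ is close to $\gamma$.

Let $T\in(0,\infty]$ be the first singular time. The curvature is bounded on compact subintervals of $[0,T)$. By uniqueness \cite{CY07}, $\Gamma_t$ is therefore $O(k)\times O(m)$-invariant for $t<T$. We call a time $t'$ \emph{admissible} if there is no singular point with $t\leq t'$, except possibly one at $(0,T)$ of type $k$ and with axis $\R^k\times\{0\}$.

\begin{lem}\label{lem:min}
Let $t'$ be admissible. Then $H>0$ at all regular points with $t\leq t'$. Let $W$ be a closed ball about the origin, or its intersection with a closed half-space. Let $Z$ be a smooth function on the regular part of the flow in $W\times[0,t']$ which is bounded below and satisfies $\Lc Z\geq0$. If $Z\geq0$ at $t=0$ and on $\pa W$, then $Z\geq0$.
\end{lem}

\begin{proof}
We know that $H>0$ at $t=0$, outside a large ball, and near the singular point. On the remaining compact set the maximum principle gives $H>0$. The quotient $Z/H$ is a supersolution for $\pa_t-\Delta-2\ip{\nabla\log H}{\nabla\,\cdot\,}$. Its lower limit at the singular point is non-negative, because $H\to\infty$ there. So the maximum principle applies to $Z/H$ after removing an arbitrarily small neighbourhood of that point.
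\end{proof}

We write $\nu_x$ for the $\R^k$ component of $\nu$.

\begin{lem}\label{lem:mono}
Given $t_*$ and a sufficiently large $R$, there is $\kappa>0$ such that the following hold at regular points up to any admissible time $t'\leq t_*$:
\begin{enumerate}[(a)]
\item $K_t\cap\{x=0\}$ is a round ball if $t<T$, and is empty if $t>T$;
\item $\nu_x$ is a multiple of $x$;
\item in $B_R$ we have $J\geq\kappa|x|^2$, and also $\ip{y}{\nu}\geq\kappa|y|^2$ if $t<T$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $t<T$, symmetry makes $\Gamma_t$ orthogonal to $\{x=0\}$. The intersection thus moves by an isotopy and remains a single round sphere. If $T\leq t'$, its radius tends to zero as $t\to T$, because the tangent flow at $(0,T)$ is a cylinder. Since $H>0$, the regions $K_t$ are strictly decreasing, and so they miss $\{x=0\}$ for $t>T$.

(b) For $t<T$ this follows from symmetry. At later regular points $x\neq0$ by (a), so it suffices to show that $Z=x_i\nu_j-x_j\nu_i$ vanishes for $i,j\leq k$. This function comes from a rotation, so $\Lc Z=0$. It vanishes at $t=0$, and hence so does $\pa_tZ$. On the flow rescaled by $\lambda^{-1}$, the corresponding function is $Z/\lambda$, and by (F2) its second time derivative is uniformly bounded near the unit sphere. Hence $Z=O(|X|^{-3})$ for $t\leq t_*$, and $Z/H\to0$ at infinity. Lemma \ref{lem:min} applied to $\delta H\pm Z$ on large balls gives $|Z|\leq\delta H$ for every $\delta>0$.

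(c) For a unit vector $e\in\R^k$, consider $Z=-\ip{\nu}{e}-\kappa\ip{x}{e}$ on $W=\overline{B}_R\cap\{\ip{x}{e}\geq0\}$. Then $\Lc Z=\kappa|A|^2\ip{x}{e}\geq0$. By (b), $Z$ vanishes where $\ip{x}{e}=0$, and elsewhere $Z=(J/|x|^2-\kappa)\ip{x}{e}$. For small $\kappa$ this is non-negative at $t=0$ by the formula for $J$, and on $\pa B_R$ by \eqref{eq:far}. So $Z\geq0$, which is the first inequality. For the second, we argue in the same way with $\ip{\nu}{e}-\kappa\ip{y}{e}$ and $e\in\R^m$, using the $O(m)$ symmetry.
\end{proof}

The next lemma is the simplest form of our key estimate.

\begin{lem}\label{lem:late}
If $t_*$ is sufficiently large and admissible, then $JH>m/3$ at the regular points of $\Gamma_{t_*}$. Consequently $T<\infty$.
\end{lem}

\begin{proof}
Fix $c\in(m/3,\gamma)$. By \eqref{eq:J}, \eqref{eq:inverse} and \eqref{eq:key},
\[\Lc\Big(J-\frac cH\Big)\geq\Big(2c-\frac m2\Big)\frac{|A|^2}{H}\geq\frac m6\cdot\frac Hn\geq\frac{H}{3n}.\]
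Therefore
\[Z=J-\frac cH+\frac{t_*-t}{3n}H\]
satisfies $\Lc Z\geq0$. On $\Gamma_0$ we have $J>c/H$ outside a compact set, so $Z\geq0$ at $t=0$ once $t_*$ is large. For $t\leq t_*$, the function $Z$ is positive outside a large ball by \eqref{eq:far}, and it is bounded below near the singular point. By Lemma \ref{lem:min}, $Z\geq0$, and at $t=t_*$ this says that $JH\geq c$.

If $T=\infty$, all times would be admissible. But $J$ vanishes on $\Gamma_{t_*}\cap\{x=0\}$, which would be non-empty by Lemma \ref{lem:mono}(a).
\end{proof}

\begin{lem}\label{lem:first}
The origin is the only singular point at time $T$. It has type $k$ and axis $\R^k\times\{0\}$.
\end{lem}

\begin{proof}
Lemma \ref{lem:mono}(c) gives $\ip{(-x,y)}{\nu}\geq\kappa|X|^2$ in $B_R$ for $t<T$. By (F3), the only singular point at time $T$ is the origin.

The flow is noncollapsed on $[0,T)$. Indeed, the inscribed and outer radii are bounded below by a multiple of $1/H$ at $t=0$, and also outside a large ball by \eqref{eq:far}. Andrews' maximum principle extends this bound to the interior \cite{And12,ALM13}, see \cite[Remark 1.7]{HK17}. By \cite[Theorem 1.14]{HK17}, every tangent flow at $(0,T)$ is a sphere or cylinder of multiplicity one. Its axis is invariant under $O(k)\times O(m)$, so it is $\{0\}$, $\R^k$ or $\R^m$. Since $J\geq0$, only $\R^k$ is possible.

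It remains to prove nondegeneracy. On the rescaled flow let $\Box=\pa_\tau-\Delta+\frac12\ip{X}{\nabla\,\cdot\,}$. Then $\Box\nu=|A|^2\nu$, and
\[\Box\phi=-\tr_MD^2\phi+\tfrac12\ip{X}{D\phi}\]
for functions $\phi$ on $\R^{n+1}$. Fix $\delta>0$, and let $\phi=x_1h^2$ with $h=a^2-|x|^2$. We work on the part of the rescaled flow which is a graph over $\{|x|\leq a,\ x_1\geq0\}$. There $|A|^2\to\frac12$ and $\nu_x\to0$ as $\tau\to\infty$. Also $D^2\phi(\nu,\nu)=O(x_1|\nu_x|^2)$, since $\nu_x$ is a multiple of $x$. A direct computation now gives
\[(\Box-|A|^2)(e^{-\delta\tau}\phi)=-e^{-\delta\tau}x_1\Big(\delta h^2+(2|x|^2-4k-8)h+8|x|^2+o(1)\Big).\]
Choose $a$ with $\delta(a^2-2k-4)>4k+8$. Treating $|x|^2\geq2k+4$ and $|x|^2\leq2k+4$ separately, we see that the bracket is positive for all $\tau$ beyond some $\tau_0$.

By Lemma \ref{lem:mono}, $-\nu_1\geq0=\phi$ on the boundary of our region, and $-\nu_1$ is at least a positive multiple of $\phi$ at time $\tau_0$. The maximum principle gives $-\nu_1\geq c_\delta e^{-\delta\tau}\phi$ for $\tau\geq\tau_0$, with $c_\delta>0$. As $\delta$ is arbitrary, $\nabla u$ does not decay exponentially. So the second alternative of Theorem \ref{thm:normal} holds, and the $O(k)$ symmetry forces $I=\{1,\dots,k\}$.
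\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Take $t_*>T$ large enough for Lemma \ref{lem:late}, and let $t''$ be the supremum of the admissible times in $[0,t_*]$. By Lemma \ref{lem:first} and Theorem \ref{thm:SWX}, $t''>T$. For $t$ close to $t''$, the decreasing regions $K_t\cap\overline{B}_R$ stay a definite distance from $\{x=0\}$, by Lemma \ref{lem:mono}(a). So $J$ has a positive lower bound there by Lemma \ref{lem:mono}(c), and $t''$ is admissible by (F3). The singular set is closed and is bounded on bounded time intervals, so $t''=t_*$. Lemma \ref{lem:late} and $H>0$ give the remaining claims.
\end{proof}

\section{Construction of a thin handle}\label{sec:handle}

In this section $M=\pa K$ is any closed hypersurface and $D$ is a $k$-disc as in Section \ref{sec:intro}, with $1\leq k\leq n-1$. We construct a family of handles along $D$ whose centres are modelled on the hyperboloid.

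After an isotopy of $D$, we may assume that near its boundary $D$ is a union of segments normal to $M$. We may also assume that, in suitable Euclidean coordinates, it contains a flat disc $D_0=\{(x,0):|x|\leq3s_0\}$ in its interior. We extend $D$ slightly into $K$ along the normal segments, and let $\rho$ be the distance to the extended disc. Next we choose a smooth function $z$ near $D$ such that:
\begin{enumerate}[(i)]
\item near $\pa D$, $z$ is the signed distance to $M$, and $z>0$ exactly outside $K$;
\item near $D_0$, $z=z_0-|x|^2/2$ for a constant $z_0$;
\item along the extended disc, $V:=\nabla z$ is tangent to the disc and vanishes only at the origin.
\end{enumerate}
To do so, we define $z$ on the disc with a single critical point, extend it by nearest point projection, and patch it to the signed distance with a cut-off function. For small $\rho_0>0$, set
\[U=\{\rho\leq2\rho_0,\ z\geq-\rho_0\}.\]
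This is a compact neighbourhood of $D$. Let $U_0$ be the part of $U$ lying over $\{(x,0):|x|\leq s_0\}$. Then $V=(-x,0)$ on $U_0$, and $|V|$ has a positive lower bound on $U\setminus U_0$. From now on $J=\ip{V}{\nu}$ refers to this field.

Let $g:(0,\infty)\to[0,\infty)$ be smooth and non-increasing, with $g(\rho)=\log(\rho_0/\rho)$ for $\rho\leq\rho_0/2$ and $g(\rho)=0$ for $\rho\geq\rho_0$. We put $g(0)=\infty$. Let $\chi$ be a cut-off function on $U$ which depends only on $|x|$, equals $1$ on $U_0$, and is supported over $\{(x,0):|x|\leq2s_0\}$. For small $\eps>0$ and $0<\sigma\leq1$, define
\[\zeta=z-\eps\chi\log\sqrt{\sigma^2+|x|^2},\qquad K^{\eps,\sigma}=K\cup\{X\in U:\zeta\leq\eps g(\rho)\}.\]
Thus we add to $K$ a tube of radius $\rho_0e^{-\zeta/\eps}$ about $D$, which flares out to join $M$ smoothly. The hypersurface $M^{\eps,\sigma}=\pa K^{\eps,\sigma}$ is obtained from $M$ by attaching a $k$-handle along $D$. In $U_0$ it is given by $|y|=r(|x|)$, where
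\begin{equation}\label{eq:profile}
r(s)=\eta\sqrt{\sigma^2+s^2}\,e^{s^2/2\eps},\qquad\eta=\rho_0e^{-z_0/\eps}.
\end{equation}
We also allow $\sigma=0$, which gives a hypersurface with one conical point at the origin.

\begin{lem}\label{lem:handle}
The hypersurfaces $M^{\eps,\sigma}$ have the following properties.
\begin{enumerate}[(a)]
\item As $\eps\to0$, they converge to $M$ smoothly away from $D$, and as measures on $\R^{n+1}$, uniformly in $\sigma$.
\item If $M$ is strictly $\ell$-convex with $k+1\leq\ell\leq n$, then so is $M^{\eps,\sigma}$ for small $\eps$ and all $\sigma\in(0,1]$.
\item Let $c$ be a continuous function on $U$ which equals $m/3$ near the origin. There is $\Lambda>0$ such that, for all small $\eps$,
\begin{equation}\label{eq:initial}
J>0\qquad\text{and}\qquad J(H+\Lambda J)>c
\end{equation}
on $M^{\eps,0}\cap U\setminus\{0\}$, and also on $M\cap U$.
\end{enumerate}
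\end{lem}

\begin{proof}
All constants in this proof are independent of $\eps$ and $\sigma$. The smooth convergence away from $D$ is clear from the definition. Since $J=1$ on $M\cap U$, both (b) and (c) hold outside $U\cap\{\rho\leq\rho_0/2\}$, provided $\Lambda$ is large. We divide the remaining region into two parts.

\smallskip
\noindent\textbf{Case 1: The central part $U_0$.}
For $s\leq s_0$, the factor $\eta e^{s^2/2\eps}$ in \eqref{eq:profile} is exponentially small in $1/\eps$. Hence $r'$, $rr'/s$ and $rr''$ tend to zero uniformly as $\eps\to0$. By \eqref{eq:curv}, the principal curvatures multiplied by $r$ tend to $1$ ($m-1$ times) and $0$ ($k$ times). This gives (b). When $\sigma=0$ we have $J>0$ and
\[JH=(m-1+o(1))\frac{sr'}{r}=(m-1+o(1))\Big(1+\frac{s^2}{\eps}\Big).\]
This exceeds $c$ near the origin because $m-1>m/3$, and elsewhere because $\eps$ is small. So (c) holds.

\smallskip
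\noindent\textbf{Case 2: Outside $U_0$.}
Here $\zeta=z+O(\eps)$ in $C^2$. Put $\beta=\eps/\rho$, so that $\nu=(\nabla\zeta+\beta\nabla\rho)/w$ with $w=|\nabla\zeta+\beta\nabla\rho|$. By (iii), the components of $V$ and $\nabla\zeta$ normal to the disc are $O(\rho)$. Therefore
\begin{equation}\label{eq:normal}
w^2=|V|^2+\beta^2+O(\eps),\qquad wJ=|V|^2+O(\eps),\qquad w\ip{\nu}{\nabla\rho}=\beta+O(\rho).
\end{equation}
In particular $J\geq1/(C(1+\beta))$.

We have $D^2\rho=\Theta/\rho+O(1)$, where $\Theta$ is the projection onto the $(m-1)$-dimensional space of directions normal to the disc and orthogonal to $\nabla\rho$. On tangent vectors, it follows that
\[wA=D^2z+\frac{\eps}{\rho^2}\big(\Theta-d\rho\otimes d\rho\big)+O(\beta).\]
Let $\Pi$ be a tangent $\ell$-plane with $\ell\geq k+1$. By a dimension count, $\Pi\oplus\R\nu$ contains a line in the image of $\Theta$. So $\tr_\Pi\Theta\geq1-|\Theta\nu|^2\geq1-C\rho^2$. Also $\tr_\Pi(d\rho\otimes d\rho)\leq1-\ip{\nu}{\nabla\rho}^2$. Since $\eps\leq C\beta$, we conclude that
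\begin{equation}\label{eq:trace}
w\tr_\Pi A\geq\tr_\Pi D^2z+\frac{\beta^2}{\eps}\ip{\nu}{\nabla\rho}^2-C\beta.
\end{equation}
Taking $\ell=n$ gives a lower bound for $wH$.

Fix $\beta_0\in(0,1]$. Where $\beta\geq\beta_0$, we have $\rho\leq\eps/\beta_0$, so $\ip{\nu}{\nabla\rho}$ has a positive lower bound by \eqref{eq:normal}. For small $\eps$, \eqref{eq:trace} then gives
\[w\tr_\Pi A\geq\frac{\beta^2}{C'\eps}\qquad\text{and}\qquad JH\geq\frac{1}{C'\eps},\]
where $C'$ depends on $\beta_0$. So (b) and (c) hold at these points.

Where $\beta\leq\beta_0$, we have $J\geq1/C$ and $H\geq-C$, which gives (c) for large $\Lambda$. At these points $\zeta\leq\eps\log(\beta_0\rho_0/\eps)$, which tends to zero. They therefore approach $M$, and $\nu=\nabla z+O(\beta_0)$. If the sum of the $\ell$ smallest principal curvatures of $M$ is at least $\mu>0$, then the right hand side of \eqref{eq:trace} is at least $\mu-C\beta_0-o(1)$. Choosing $\beta_0$ small proves (b).

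\smallskip
It remains to prove convergence as measures. For small $\delta$ and $\eps$, the two cases show that $\ip{V+\nabla\rho}{\nu}\geq1/C$ on $M^{\eps,\sigma}\cap U\cap\{\rho\leq\delta\}$. We apply the divergence theorem to $V+\nabla\rho$ on $K^{\eps,\sigma}\cap U\cap\{\rho\leq\delta\}$. The divergence is at most $C/\rho$, and the other parts of the boundary have area at most $C\delta^{m-1}$. So this part of $M^{\eps,\sigma}$ has area at most $C\delta^{m-1}$. As $m\geq2$, this completes the proof of (a).
\end{proof}

\section{Smooth retraction of the handle}\label{sec:retraction}

In this section we show that the handle disappears after forming exactly one singularity. We keep the notation of Section \ref{sec:handle}.

We first choose the function $c$. By \eqref{eq:J}, $|E|\leq C_0(1+|A|)$ in $U$ for some constant $C_0$. Fix a smooth function $c\geq m/3$ on a neighbourhood of $U$ which equals $m/3$ near the origin and is at least $2\sqrt n\,C_0$ outside $U_0$. On any hypersurface in $U$ we then have
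\begin{equation}\label{eq:structure}
HE\geq-\tfrac32c|A|^2\qquad\text{wherever }H\geq\sqrt n.
\end{equation}
In $U_0$ this is \eqref{eq:key}. Outside $U_0$ it follows from $H\leq\sqrt n|A|$ and $|A|\geq1$. Let $\Lambda$ be given by Lemma \ref{lem:handle}(c).

The next result says that \eqref{eq:initial} prevents singularities for a definite time, however thin the handle is. It does not assume mean convexity.

\begin{prop}\label{prop:barrier}
There is $B>0$, depending only on $U$, $V$, $c$ and $\Lambda$, with the following property. Let $0\leq t'<t''\leq1/B$. Suppose that a flow is smooth near
\[(U\times\{t'\})\cup(\pa U\times[t',t''])\]
and satisfies \eqref{eq:initial} on this set. Then it has no singular point in $U\times[t',t'']$.
\end{prop}

\begin{proof}
Let $\lambda=\Lambda+Bt$, so that $\Lambda\leq\lambda\leq\Lambda+1$, and define
\[Q=H+\lambda J,\qquad F=J-\frac cQ.\]
We claim that if $B$ is large, then $\Lc F\geq0$ at every point where $Q>0$ and $F\geq0$. The constants below do not depend on $B$.

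At such a point, $J>0$ and $Q\geq c/J\geq1/C$. We have $\Lc Q=\lambda E+BJ$, so \eqref{eq:inverse} gives
\[\Lc F=\Big(1+\frac{c\lambda}{Q^2}\Big)E+\frac{2c|A|^2}{Q}+\frac{cBJ}{Q^2}+\frac{2c|\nabla Q|^2}{Q^3}-\frac{2\ip{\nabla c}{\nabla Q}}{Q^2}+\frac{\tr_MD^2c}{Q}.\]
The two gradient terms sum to at least $-|\nabla c|^2/(2cQ)$. Hence
\begin{equation}\label{eq:F}
\Lc F\geq\Big(1+\frac{c\lambda}{Q^2}\Big)E+\frac{2c|A|^2}{Q}+\frac{cBJ}{Q^2}-\frac CQ.
\end{equation}

Note that $|H-Q|\leq C$. So by \eqref{eq:structure} there is $Q_0$, independent of $B$, such that for $Q\geq Q_0$ the first term in \eqref{eq:F} is at least $-\frac74c|A|^2/Q$. Increasing $Q_0$, we also have $\frac14c|A|^2\geq cH^2/(4n)\geq C$. Thus $\Lc F\geq0$ when $Q\geq Q_0$. When $Q\leq Q_0$, we have $J\geq c/Q_0$, and \eqref{eq:F} gives
\[\Lc F\geq\frac{|A|^2}{C}-C(1+|A|)+\frac BC.\]
This is non-negative if $B$ is large. The claim follows.

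On the set in the statement, \eqref{eq:initial} gives $Q>0$ and $F>0$. By compactness, $F\geq\delta>0$ there. Consider the maximal interval $[t',t^\sharp)\subset[t',t'']$ on which the flow is smooth in $U$ with $Q>0$ and $F>0$. On this interval $(\pa_t-\Delta)F\geq0$, so $F\geq\delta$ by the maximum principle. It follows that $Q\geq1/C$ and $\ip{V}{\nu}\geq\delta$. As $V$ is continuous, (F3) shows that the flow is smooth in $U$ at time $t^\sharp$. The bounds on $Q$ and $F$ hold at that time too, so $t^\sharp=t''$.
\end{proof}

We can now remove a handle with a single singularity.

\begin{prop}\label{prop:remove}
Let $M$ be a closed hypersurface with smooth evolution $M_t$, and let $D$ be a $k$-disc as in Section \ref{sec:intro}, with $0\leq k\leq n-1$. Let $\bar t>0$ be sufficiently small, and let $\mathcal U$ be a neighbourhood of $M_{\bar t}$ in the smooth topology. Then there is a flow $\{M'_t\}$ such that:
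\begin{enumerate}[(1)]
\item $M'_0$ is obtained from $M$ by attaching a $k$-handle along a disc isotopic to $D$;
\item there is exactly one singular point with $t\leq\bar t$, and it has type $k$;
\item $M'_{\bar t}$ is smooth and belongs to $\mathcal U$.
\end{enumerate}
If $M=\pa K$ is strictly $\ell$-convex and $k+1\leq\ell\leq n$, then $M'_0$ can be taken strictly $\ell$-convex.
\end{prop}

\begin{proof}
If $k=0$, we add a small round sphere which vanishes before time $\bar t$. So let $k\geq1$, and let $\Mc^{\eps,\sigma}$ be a flow starting from $M^{\eps,\sigma}$. We choose $\bar t$, $\eps$ and $\sigma$ in this order.

\smallskip
\noindent\textbf{Step 1: The choice of $\bar t$ and $\eps$.}
We require that $\bar t\leq1/B$ and that $M_t$ is smooth beyond time $\bar t$. By Lemma \ref{lem:handle} and (F2), we can also arrange the following for all small $\eps$ and all $\sigma\in(0,1]$. Up to time $\bar t$, the flow $\Mc^{\eps,\sigma}$ is smooth outside the interior of $U$ and satisfies \eqref{eq:initial} on $\pa U$.

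Consider any limit of the flows $\Mc^{\eps,\sigma}$ as $\eps\to0$, with $\sigma$ arbitrary. By Lemma \ref{lem:handle}(a), its initial measure is that of $M$. By the avoidance principle, its support lies in the smooth flow $M_t$. By the monotonicity formula and local regularity, it is a union of components of that flow, with multiplicity one. No component is missing, by (F2) applied away from $D$. So the limit is $M_t$, and by (F1) the convergence is smooth at time $\bar t$.

We can therefore fix $\eps$ so small that (3) holds for every $\sigma\in(0,1]$. We also require that the conclusions of Lemma \ref{lem:handle}(b) and (c) hold, and that $\eta^2\leq1/(10n)$ in \eqref{eq:profile}.

\smallskip
\noindent\textbf{Step 2: The singularity.}
Let $\sigma_j\to0$ and write $\Mc^j=\Mc^{\eps,\sigma_j}$. By \eqref{eq:profile}, the initial data have uniformly bounded area ratios, and $\sigma_j^{-1}M^{\eps,\sigma_j}\to\Gamma_0$ smoothly on compact sets. After passing to a subsequence, the flows rescaled by $\sigma_j^{-1}$ converge to a flow $\{\Gamma_t\}$ as in Proposition \ref{prop:model}.

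We claim that for large $j$, the flow $\Mc^j$ has exactly one singular point with $t\leq\sigma_j^2t_*$, that this point has type $k$, and that \eqref{eq:initial} holds in $U$ at time $\sigma_j^2t_*$. Theorem \ref{thm:stable} provides one such singular point, and excludes all others in a fixed neighbourhood of $(0,T)$ in the rescaled flow. So if the claim fails, then along a subsequence there are points $(X_j,t_j)$ of $\Mc^j$, with $X_j\in U$, of one of two kinds. Either they are singular points outside that neighbourhood with $t_j\leq\sigma_j^2t_*$, or they are points with $t_j=\sigma_j^2t_*$ at which \eqref{eq:initial} fails. Passing to a further subsequence, we are in one of three situations.
\begin{enumerate}[(i)]
\item The sequence $X_j/\sigma_j$ is bounded. Then the rescaled points converge to a regular point of $\{\Gamma_t\}$, near which the convergence is smooth. So they are regular. If $t_j=\sigma_j^2t_*$, then eventually $J>0$ and $JH>m/3=c(X_j)$, by Proposition \ref{prop:model} and the scale invariance of $JH$.
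\item We have $X_j\to0$ and $|X_j|/\sigma_j\to\infty$. We rescale by $|X_j|^{-1}$. The initial data then converge smoothly to $\Gamma_\infty$ away from the origin, and the rescaled times tend to zero. By (F2) and \eqref{eq:cone}, the points are regular, with $J>0$ and $JH\to\gamma>m/3$.
\item The points $X_j$ converge to some $X\neq0$. Near $X$ the initial data converge smoothly to $M^{\eps,0}$, and $t_j\to0$. By (F2) and Lemma \ref{lem:handle}(c), the points are regular and satisfy \eqref{eq:initial}.
\end{enumerate}
Each situation is contradictory, so the claim holds.

\smallskip
\noindent\textbf{Step 3: The retraction.}
Fix $j$ large. By Steps 1 and 2, Proposition \ref{prop:barrier} applies to $\Mc^j$ with $t'=\sigma_j^2t_*$ and $t''=\bar t$. So there is no further singular point up to time $\bar t$, and $\Mc^j$ is the required flow.
\end{proof}

The main theorems now follow by induction.

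\begin{proof}[Proof of Theorem \ref{thm:main}]
That (2) implies (1) follows from Theorem \ref{thm:SWX}, as a singularity of type $0$ removes a small round sphere. Openness follows from Lemma \ref{lem:open}.

We prove that (1) implies (2) by induction on $N$, the case $N=0$ being trivial. Let $\{M_t\}$ be a flow as in (2) for $\Sigma_1,\dots,\Sigma_N$. An isotopy from $\Sigma_1$ to $M_0$ carries the disc of the first handle to a disc $D$ with boundary on $M_0$. We apply Proposition \ref{prop:remove} with $\bar t$ less than the first singular time of $\{M_t\}$, and with $\mathcal U$ the neighbourhood of $M_{\bar t}$ given by Lemma \ref{lem:open}.

The resulting flow starts from a hypersurface isotopic to $\Sigma_0$. It has one singular point before time $\bar t$, of type $k_1$, and $M'_{\bar t}$ is isotopic to $\Sigma_1$. After time $\bar t$ it has singular points of types $k_2,\dots,k_N$, with the correct slices between them, by Lemma \ref{lem:open}. Since the isotopy class is constant between singular times, (2) holds.
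\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\Omega_i=\{f\geq a_i\}$ and $\Omega_N=\emptyset$. We use induction on $N$. After an isotopy, we may assume that $\Omega_1$ is strictly $\ell$-convex or empty, and that its flow $\{K_t\}$ has the required singular points and passes through $\Omega_2,\dots,\Omega_{N-1}$ at regular times. By Morse theory, $\Omega_0$ is a regular neighbourhood of $\Omega_1\cup D$ for a $k_1$-disc $D$ attached to the outside of $\Omega_1$.

We apply Proposition \ref{prop:remove} as in the previous proof. Since $k_1+1\leq\ell$, we obtain a strictly $\ell$-convex domain $K'_0\supset\Omega_1$ whose flow $\{K'_t\}$ satisfies (1). The region between $\pa\Omega_1$ and $\pa K_{\bar t}$ is a collar. So one isotopy carries the nested domains
\[\Omega_0\supset\Omega_1\supset\Omega_2\supset\cdots\qquad\text{to}\qquad K'_0\supset K_{\bar t}\supset\Omega_2\supset\cdots.\]
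The boundaries of $K_{\bar t},\Omega_2,\dots,\Omega_{N-1}$ are disjoint and lie in the interior of $\Omega_1$. By Lemma \ref{lem:open}, the corresponding slices of $\{K'_t\}$ are as close to them as we wish, provided $\mathcal U$ is small. A further small isotopy supported near these boundaries gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Let $\Omega$ be a large round ball. A handle decomposition of $\Omega$ with indices at most $\ell-1$ gives a function $f$ as in Theorem \ref{thm:convex}, whose superlevel sets are the successive unions of handles.

(1) Let $W\subset\Omega$ be a tubular neighbourhood of $Y$. It has a handle decomposition with indices at most $d$. The distance from a generic point decomposes the closure of $\Omega\setminus W$, starting from $\pa\Omega$, into one $(n+1)$-handle and handles of indices $j+n-d$ with $0\leq j\leq d$ \cite[Section 6.2]{GS99}. Read in the opposite direction, this builds $\Omega$ from $W$ using handles of index at most $d+1$. If $d\leq n-2$, we apply Theorem \ref{thm:convex} with $\ell=d+2$.

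Conversely, by Theorem \ref{thm:SWX} the complement of $K_t$ changes only by the attachment of handles of index $n+1-k\geq2$. It therefore stays connected and simply connected. By Alexander duality, this fails for the complement of $W$ when $d\geq n-1$.

(2) Take $Y$ to be a round $\Sb^{p-1}$. Then $W$ consists of a $0$-handle and a $(p-1)$-handle, and attaching a $p$-handle along the flat disc spanning $Y$ gives a ball. Here $p\leq n-1$ because $q\geq2$.

(3) Let the group have $a$ generators and $b$ relators. Decompose $\Omega$ into a $0$-handle, $a$ cancelling pairs of $1$- and $2$-handles, and $b$ cancelling pairs of $2$- and $3$-handles. Slide the last $b$ two-handles over the first $a$, so that their attaching circles represent the relators. Let $W$ be the union of the $0$-handle, the $1$-handles and these $b$ two-handles. Then $\pi_1(W)$ is the given group. So is $\pi_1(\pa W)$, because $W$ is built from $\pa W$ using handles of index at least $n-1\geq3$. All the handles of $\Omega$ have index at most $3\leq n-1$, so Theorem \ref{thm:convex} applies.
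\end{proof}

\begin{rem}
Each handle in our construction is much thinner than those attached before it, so the singular times are at widely separated scales. We prescribe the number, order and types of the singularities and the isotopy classes of the time slices. We do not prescribe the times or positions of the singularities.
\end{rem}

\end{document}
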